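# Stabilization of the Adams $E_2$-term along $Sq^0$-families, and the New Doomsday Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Li proved that $h_0$ acts nontrivially on the $Sq^0$-family $x_j$ on the Adams 5-line. We prove that every nonzero class acts nontrivially on almost all members of every nontrivial $Sq^0$-family, in every filtration, with an explicit bound. This follows from a Künneth isomorphism for the cohomology of the Steenrod algebra. We also show that each Adams line has finitely many $Sq^0$-families of indecomposables, and we prove Hưng's conjecture on $Sq^0$-nilpotence. We then prove the New Doomsday Conjecture for every family on which some positive Steenrod square acts nontrivially. This covers six of the seven indecomposable families on the 4-line.

## 1. Introduction

Let $A$ be the mod 2 Steenrod algebra and $\mathcal E^{s,t}=\operatorname{Ext}_A^{s,t}(\mathbb F_2,\mathbb F_2)$. There are operations $Sq^i:\mathcal E^{s,t}\to\mathcal E^{s+i,2t}$, and $Sq^0$ is a ring map commuting with all of them. A *family* is a sequence $a_n=(Sq^0)^na_0$ in positive filtration. It is *nontrivial* if every $a_n$ is nonzero. We write $\nu(w)$ for the 2-adic valuation of $w$.

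Minami's New Doomsday Conjecture [Mi] says that only finitely many members of a nontrivial family survive in the Adams spectral sequence. The Uniform Doomsday Conjecture [BX] predicts differentials $d_r(a_n)=c\,b_n\ne0$ for large $n$, with $r$ and $c$ fixed and $\{b_n\}$ a family.

### Previous results

- Lin [Li] and Chen [C] determined $\mathcal E^{s}$ for $s\le5$. The indecomposable families on the 4-line are $\mathsf d_n,e_n,f_n,g_{n+1},p_n,D_3(n),p'_n$.
- The New Doomsday Conjecture holds on the 1-line [A] and the 2-line [HHR]. On the 3-line it holds for $c_n$ by Bruner's formulas [BMMS], and for $h_n^3$ by Burklund and Xu [BX].
- Bruner's formulas also give differentials on higher lines, but their targets lie beyond the known range of $\mathcal E$. The main theorem of Li and Li [LL] is that $h_0x_j\ne0$ for $j\ge3$, where $x_j\in\mathcal E^{5,21\cdot2^{j+1}}$. It gives both conjectures for $e_n$.
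- Davis [D] proved that a fixed nonzero class has nonzero product with $h_n$ for large $n$.
- Wang and Palmieri determined the kernel of $Sq^0$ for $s\le4$; see [P]. Hưng [H] conjectured that $Sq^0$-nilpotence is bounded on each line. Palmieri [P, §1] asked whether $(Sq^0)^{-1}\mathcal E$ is finite-dimensional in each bidegree, and whether the dimensions are bounded on each line.

### New results

**Theorem A.** *Let $s,u,w\ge1$.*

1. *The multiplication map*
$$\bigoplus_{a+b=s}\mathcal E^{a,u}\otimes\mathcal E^{b,w}\longrightarrow\mathcal E^{s,u+w}$$
*is injective if $2^{\nu(w)}\ge4^{s-1}u$, and bijective if $2^{\nu(w)}\ge4^su$.*
2. *$\mathcal E^{s,w-u}=0$ if $2^{\nu(w)}>4^su$.*
3. *$Sq^0:\mathcal E^{s,w}\to\mathcal E^{s,2w}$ is injective if $\nu(w)\ge2s-5$, and bijective if $\nu(w)\ge2s-3$.*

The relations $h_0h_1=h_0h_2^2=0$ show that the injectivity bound in (1) is sharp for $s=2,3$. The indecomposables $D_3(0)\in\mathcal E^{4,65}$ and $V'_0\in\mathcal E^{5,257}$ show that $4^{s-1}u$ does not suffice for bijectivity. The classes $h_0^4$ and $Ph_2$ show that the injectivity bound in (3) is sharp for $s=4,5$.

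**Corollary B.**

1. *Let $\{a_n\}$ be any nontrivial family in $\mathcal E^s$, and let $0\ne c\in\mathcal E^{\sigma,u}$ with $u\ge1$. Then $c\,a_n\ne0$ whenever $2^n\ge4^{s+\sigma-1}u$. In particular, $h_0a_n\ne0$ for $n\ge2s$.*
2. *For $s\ge3$, an element of $\mathcal E^s$ killed by a power of $Sq^0$ is killed by $(Sq^0)^{2s-5}$.*
3. *For each $s\geq1$, the indecomposables in $\mathcal E^s$ are spanned by finitely many families, and $\sup_t\dim\mathcal E^{s,t}<\infty$.*

Part (1) extends the nonvanishing theorems of Li–Li and Davis to all families and all multipliers. Part (2) proves Hưng's conjecture, and part (3) answers Palmieri's questions.

**Theorem C.** *Let $a\in\mathcal E^{s,w}$ and $i\ge1$. Suppose that $Sq^ia\ne0$ and $2^{\nu(w)}\ge4^{s+i}\,i$. Then $a$ supports a nonzero Adams differential of length at most $2i+1$.*

*Hence the New Doomsday Conjecture holds for every family $\{a_n\}$ such that $\{Sq^ia_n\}$ is nontrivial for some $i\ge1$.*

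For $a=h_j$ and $i=1$, the hypothesis is exactly Adams's condition $j\ge4$.

**Theorem D.**

1. *If $\{a_n\}$ is a family in $\mathcal E^s$ and $\{Sq^1a_n\}$ is nontrivial, then $d_2(a_n)=h_0Sq^1a_{n-1}\ne0$ for $n\ge2s+2$. There are infinitely many such families on every line $s\ge2$.*
2. *For $n\ge10$, the following differentials are nonzero:*
$$d_2(p_n)=h_0h_{n-1}p'_{n-1},\qquad d_2(D_3(n))=h_0K_{n-1},\qquad d_2(p'_n)=h_0T_{n-1}.$$
3. *For $n\ge12$, we have $d_3(f_n)=h_1Sq^2f_{n-1}\ne0$ on the $E_3$-page, and $\mathsf d_n$ supports a nonzero differential of length at most 5.*

So $g$ is the only indecomposable family on the 4-line that we leave open. Our thresholds are uniform and are not optimized for individual families. For $h_0x_j$, Theorem A applies when $j\ge9$, with no computational input; for smaller $j$ see [LL].

As in [BX, LL], we use the Cartan–Eilenberg spectral sequence. The new step is to apply it to all free unstable modules at once, which gives a recursion that can be iterated.

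## 2. A recursion for free unstable modules

Modules are graded, bounded below and of finite type. Write $\operatorname{Ext}^{s,t}(M)=\operatorname{Ext}^s_A(M,\Sigma^t\mathbb F_2)$. Let $F(k)$ be the free unstable module on a class of degree $k$, and put
$$X_k^{s,t}=\operatorname{Ext}^{s,t}(F(k)).$$
Thus $X_0=\mathcal E$.

We recall some standard facts about the category $\mathcal U$ of unstable modules [S]. The doubling functor $\Phi$ is exact, preserves tensor products, and satisfies $\Phi\Sigma=\Sigma^2\Phi$. For unstable $M$, the map $\lambda:\Phi M\to M$ given by $\Phi x\mapsto Sq^{|x|}x$ has cokernel $\Sigma\Omega M$ and kernel $\Sigma\Omega_1M$. For $k\ge1$ it gives an exact sequence
$$0\to\Phi F(k)\to F(k)\to\Sigma F(k-1)\to0.\tag{1}$$

Put $U^{p,t}(M)=\operatorname{Ext}^p_{\mathcal U}(M,\Sigma^t\mathbb F_2)$. Its dimension is the number of summands $F(t)$ in the $p$-th term of the minimal projective resolution of $M$ in $\mathcal U$. The functor $\Omega$ is left adjoint to $\Sigma$, and $\Omega_1$ is its only higher derived functor. So for $t\ge1$ there is an exact sequence
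$$U^{p,t-1}(\Omega M)\to U^{p,t}(M)\to U^{p-1,t-1}(\Omega_1M).\tag{2}$$

**Lemma 2.1.** *Let $M=\Sigma^c\Phi^aF(k)\otimes\Phi^bF(q)$, with all parameters nonnegative, and put*
$$\rho=2^q(c+2^ak)+2^b(2^q-1).$$
*Then $U^{p,t}(M)=0$ for $t>2^p\rho$.*

*Proof.* We use (2) and induction on $t$. The case $t=0$ is vacuous.

If $c\ge1$, then $\lambda=0$. So $\Omega M=\Sigma^{-1}M$ and $\Omega_1M=\Sigma^{-1}\Phi M$. These modules have the same form as $M$, with invariants at most $\rho-1$ and $2\rho-1$. If $t>2^p\rho$, then $t-1>2^p(\rho-1)$, and $t-1>2^{p-1}(2\rho-1)$ when $p\ge1$. Both outer terms of (2) therefore vanish.

If $c=0$, then $\lambda$ is injective and $\Omega_1M=0$. By (1), $\Sigma\Omega M$ has a filtration with quotients
$$\Sigma^{2^a}\Phi^aF(k-1)\otimes\Phi^bF(q)\quad\text{and}\quad\Sigma^{2^b}\Phi^{a+1}F(k)\otimes\Phi^bF(q-1),$$
where $F(-1)=0$. Each nonzero quotient has invariant $\rho$, so its desuspension has invariant at most $\rho-1$. The induction applies again. ∎

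In particular, using minimality for the lower bound,
$$U^{p,t}(\Sigma^u\mathbb F_2)\ne0\ \Longrightarrow\ u+p\le t\le2^pu,\tag{3}$$
$$U^{p,t}(F(k)\otimes F(q))\ne0\ \Longrightarrow\ t<2^{p+q}(k+1).\tag{4}$$

Let $Q\subset A$ be the exterior algebra on the Milnor primitives. The quotient $A/\!/Q$ is $A$ with degrees doubled. Put $H_qM=\operatorname{Tor}_q^Q(\mathbb F_2,M)$. The Cartan–Eilenberg spectral sequence (CESS) is
$$E_2^{p,q}=\operatorname{Ext}^p_{A/\!/Q}(H_qM,\Sigma^t\mathbb F_2)\Longrightarrow\operatorname{Ext}^{p+q,t}(M).$$
If $H_qM=\Sigma^i\Phi N$, then row $q$ is $\operatorname{Ext}^{*,(t-i)/2}(N)$, and it is zero when $t-i$ is odd. The CESS is a module over $\mathcal E$, and $x\in\mathcal E$ acts on the abutment as $Sq^0x$. For $M=\mathbb F_2$, the edge map from row 0 is $Sq^0$ [Ma, Prop. 11.10].

By the Milnor basis description of $F(k)$, its dual is the space of polynomials of homogeneous length $k$ in
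$$S=\mathbb F_2[\alpha_0,\alpha_1,\dots],\qquad|\alpha_n|=2^n,\qquad\psi(\alpha_n)=\sum_i\xi_{n-i}^{2^i}\otimes\alpha_i.$$
The surjection in (1) is dual to multiplication by $\alpha_0$. The usual coaction on $\operatorname{Ext}_Q(\mathbb F_2,\mathbb F_2)$, recalled in [LL], is the double of this one, with generators in degrees $2^{n+1}-1$. Hence $H_q\mathbb F_2=\Sigma^{-q}\Phi F(q)$. Since $Q$ acts trivially on doubles,
$$H_q(\Phi N)=\Sigma^{-q}\Phi\big(N\otimes F(q)\big).\tag{5}$$

**Lemma 2.2.** *Write $k=2m+\epsilon$ with $\epsilon\in\{0,1\}$. Then $H_0F(k)=\Sigma^\epsilon\Phi F(m)$. For $q\ge1$ we have $H_qF(k)=\Sigma^{-q}\Phi Z(k,q)$, where the modules $Z(k,q)$ are unstable and satisfy the following.*

*(a) $Z(0,q)=F(q)$, and for $k\ge1$ there is an exact sequence*
$$0\to Z(k-1,q+1)\to F(k)\otimes F(q)\to Z(k,q)\to0.$$

*(b) If $k$ is even, $Z(k,1)=F(k+1)$. If $k$ is odd, there is an exact sequence*
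$$0\to Z(k,1)\to F(k+1)\to\Phi F\big(\tfrac{k+1}2\big)\to0.$$

*(c) If $U^{p,t}(Z(k,q))\ne0$, then $k+q\le t<2^{p+q}(k+1)$.*

*Proof.* For $n\ge1$, the Milnor primitive $Q_{n-1}$ acts on $S$ as $\alpha_0\,\partial/\partial\alpha_n$. So the dual of $\bigoplus_kH_*F(k)$ is the cohomology of the Koszul complex $S[\beta_1,\beta_2,\dots]$ with differential $\alpha_0\delta$, where
$$\delta=\sum_{n\ge1}\beta_n\,\partial/\partial\alpha_n.$$
In one pair of variables, $\delta(\alpha^{2i+1}\beta^j)=\alpha^{2i}\beta^{j+1}$ and $\delta(\alpha^{2i}\beta^j)=0$. By the Künneth formula, $\delta$ is exact in positive $\beta$-degree, and its kernel in $\beta$-degree zero is $\mathbb F_2[\alpha_0,\alpha_1^2,\alpha_2^2,\dots]$. The length $k$ part of this kernel consists of the elements $\alpha_0^\epsilon f^2$. This identifies $H_0F(k)$.

A cocycle $z$ of positive $\beta$-degree satisfies $\delta z=0$. So $z=\delta z'$, and $\alpha_0z$ is a coboundary. Therefore $F(k)\to\Sigma F(k-1)$ induces zero on $H_q$ for $q\ge1$. The long exact sequence of (1) breaks into short exact sequences
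$$0\to\Sigma H_{q+1}F(k-1)\to H_q\Phi F(k)\to H_qF(k)\to0\qquad(q\ge1).$$
With (5), these define $Z(k,q)$ and prove (a).

The long exact sequence for $F(k+1)$ ends with
$$0\to\Phi Z(k,1)\to\Phi F(k+1)\to H_0F(k+1)\to\Sigma H_0F(k)\to0.$$
For even $k$, the last surjection is an isomorphism. For odd $k$, it is the double of the surjection in (1) for $F(\frac{k+1}2)$. This proves (b).

The lower bound in (c) holds because $Z(k,q)$ vanishes below degree $k+q$. The upper bound follows from (a) and (4) by induction on $k$. ∎

Thus the CESS for $X_k^{s,t}$ has the following terms:
$$\begin{array}{lll}\text{row }0:&X_{\lfloor k/2\rfloor}^{s,\lfloor t/2\rfloor},&\text{present only if }t\equiv k\pmod 2;\\[2pt]\text{row }q\ge1:&\operatorname{Ext}^{s-q,(t+q)/2}(Z(k,q)),&\text{present only if }t\equiv q\pmod 2.\end{array}\tag{6}$$

Any resolution $P_\bullet\to N$ gives a spectral sequence
$$\operatorname{Ext}^{b,t}(P_p)\Longrightarrow\operatorname{Ext}^{p+b,t}(N).\tag{7}$$
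Apply this to the minimal unstable resolution of $Z(k,q)$, and put $c=p+q$. Lemma 2.2 then gives the recursion.

**Lemma 2.3.** *If $X_k^{s,t}\ne0$, then one of the following holds.*

*(I) $t\equiv k\pmod2$ and $X_{\lfloor k/2\rfloor}^{s,\lfloor t/2\rfloor}\ne0$.*

*(II) $X_{k'}^{s-c,(t+q)/2}\ne0$ for some integers with*
$$1\le q\le c\le s,\qquad q\equiv t\pmod2,\qquad k+q\le k'<2^c(k+1).$$
*Moreover, $k'=k+1$ if $c=1$ and $k$ is even.*

## 3. Proofs of Theorem A and Corollary B

**Proposition 3.1.** *Let $0\le j\le2k$ and $j\ne k$. Let $N$ be a power of 2 with $N\ge4^sk$, the inequality being strict if $j=0$. Then $X_k^{s,j+w}=0$ for every $w\ge0$ divisible by $N$.*

*Proof.* The hypotheses force $k\ge1$. If $s=0$, nonvanishing would require $w=k-j$. Then $0<w<N$, which is impossible.

We now use induction on $N$. Let $s\ge1$, so that $w$ is even. Put $L=N/4^s$, which is a power of 2 with $L\ge k$. Suppose $X_k^{s,j+w}\ne0$. Lemma 2.3 gives a nonzero group $X_{k'}^{s',j'+w/2}$. It suffices to check that $(k',j',s',N/2)$ satisfies the hypotheses.

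*Case (I).* Here $j\equiv k\pmod2$, $k'=\lfloor k/2\rfloor$, $j'=\lfloor j/2\rfloor$ and $s'=s$. So $j'\ne k'$. Also $j'\le2k'$, since for odd $k$ parity gives $j\le2k-1$. Clearly $k'\le L/2$. If $j'=0$, then either $j=0$ and $k<L$, or $j=1$ and $k$ is odd. In both cases $k'<L/2$.

*Case (II).* Here $j'=(j+q)/2$, so $1\le j'\le k+q/2<k'$. We need $4^{s-c}k'\le N/2$, that is, $k'\le2^{2c-1}L$.

- If $c\ge2$, then $k'<2^c(k+1)\le2^{c+1}L\le2^{2c-1}L$.
- If $c=1$ and $k$ is even, then $k'=k+1\le2L$.
- If $c=1$ and $k$ is odd, then $q=1$, so $j$ is odd. This excludes $k=1$. Hence $k+1\le L$, and $k'<2L$. ∎

**Proof of Theorem A(1).** Let $P_\bullet\to\Sigma^u\mathbb F_2$ be the minimal unstable resolution. By (3), $P_a$ is a sum of modules $F(k)$ with $u+a\le k\le2^au$.

Let $C_a$ be the degree $2u$ part of $\mathbb F_2\otimes_AP_a$, regarded as a trivial $A$-module. By minimality, $P_\bullet\to C_\bullet$ is a surjective chain map when $C_\bullet$ has zero differential. Let $K_\bullet$ be its kernel.

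The module $K_a$ is a sum of modules $F(k)$ with $k\ne2u$, and copies of
$$\overline F=\ker\big(F(2u)\to\Sigma^{2u}\mathbb F_2\big).$$
The latter occur only for $a\ge1$. By (3), $\overline F$ has a resolution whose $p$-th term is a sum of modules $F(k)$ with $2u<k\le2^{p+2}u$.

So the hyper-Ext group $\operatorname{Ext}^{s,2u+w}(K_\bullet)$ is built from subquotients of groups $X_k^{b,2u+w}$ with $k\ge u$ and $k\ne2u$, where either
$$b=s-a,\ \ k\le2^au,\qquad\text{or}\qquad b\le s-1-p,\ \ k\le2^{p+2}u.$$
In both cases $4^bk\le4^su$. Proposition 3.1 with $j=2u$ gives
$$\operatorname{Ext}^{s,2u+w}(K_\bullet)=0\quad\text{if }w=0\text{ or }2^{\nu(w)}\ge4^su.\tag{8}$$

The map $P_\bullet\to C_\bullet$ induces a map of $\mathcal E$-modules, with components
$$\bigoplus_{a+b=s}C_a^*\otimes\mathcal E^{b,w}=\operatorname{Ext}^{s,2u+w}(C_\bullet)\longrightarrow\operatorname{Ext}^{s,2u+w}(P_\bullet)=\mathcal E^{s,u+w}.$$
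For $w=0$, (8) shows that it identifies $C_a^*$ with $\mathcal E^{a,u}$ for every $a$. By $\mathcal E$-linearity, it is then the multiplication map for every $w$. Its kernel is a quotient of $\operatorname{Ext}^{s-1,2u+w}(K_\bullet)$, and its cokernel embeds in $\operatorname{Ext}^{s,2u+w}(K_\bullet)$. Now apply (8). ∎

**Proof of Theorem A(2).** By (7), the group $\mathcal E^{s,w-u}=\operatorname{Ext}^{s,w}(\Sigma^u\mathbb F_2)$ is built from subquotients of groups $X_k^{s-a,w}$ with $1\le k\le2^au$. These vanish by Proposition 3.1 with $j=0$. ∎

**Proof of Theorem A(3).** In internal degree $2w$, the CESS for $\mathbb F_2$ has only even rows, and $E_2^{p,q}=X_q^{p,w+q/2}$. For $q\ge2$ and $p+q=m$, we have $4^pq\le2^{2m-3}$. By Proposition 3.1 with $j=q/2$, these terms vanish if $\nu(w)\ge2m-3$. Vanishing for $m=s-1$ makes the edge map $Sq^0$ injective. Vanishing for $m=s$ makes it surjective. ∎

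**Proof of Corollary B.** The internal degree of $(Sq^0)^na$ is divisible by $2^n$. So parts (1) and (2) follow from Theorem A(1) and A(3).

For (3), suppose $\mathcal E^{s,t}\ne0$ and consider the binary expansion of $t$. By the May spectral sequence, $t$ is a sum of $s$ numbers $2^a-2^b$. Adding or subtracting a power of 2 increases the number of runs of ones by at most one. So $t$ has at most $2s$ runs of ones.

Each run has length at most $2s$. Indeed, if digits $i,\dots,i+2s$ were all ones, then $t=w-u$ with $1\le u\le2^i$ and $\nu(w)>i+2s$. This contradicts Theorem A(2).

Suppose two consecutive runs are separated by at least $2s$ zeros. Then $t=u+w$ with $u,w\ge1$ and $2^{\nu(w)}\ge4^su$. By Theorem A(1), $\mathcal E^{s,t}$ consists of decomposables, and its dimension is bounded in terms of the lower lines.

Otherwise the odd part of $t$ is less than $2^{8s^2}$. By Theorem A(3), $\mathcal E^{s,t}$ is then the isomorphic image, under a power of $Sq^0$, of a group $\mathcal E^{s,t'}$ with $t'<2^{8s^2+2s}$. There are finitely many such groups, each finite-dimensional. Both assertions follow, the second by induction on $s$. ∎

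## 4. Proof of Theorem C

The argument uses the quadratic construction on a homotopy class, in the tradition of Toda, Kahn, Milgram and Bruner [BMMS]. Theorem A lets us apply it without knowing the target of the differential.

Let $H=H\mathbb F_2$. For a spectrum $Y$, define a filtered spectrum by
$$\Gamma^tY=\operatorname{Tot}\,\tau_{\ge t}\big(H^{\wedge\bullet+1}\wedge Y\big),$$
and put $R=\Gamma S^0$. We call the index $t$ the *weight*. We use the following standard facts; see [Le], [GIKR] and [BHS, Appendices B and C].

**(F1)** The functor $\Gamma$ is lax symmetric monoidal. So $R$ is a filtered $E_\infty$-ring, and $\Gamma$ takes values in $R$-modules. Each $R^t$ is connective, $\mathrm{gr}^0R=H$, and $\pi_{t-s}\mathrm{gr}^tR=\mathcal E^{s,t}$. The spectral sequence of $R$ is the Adams spectral sequence from $E_2$ on. In particular, if $d_2,\dots,d_{r+1}$ vanish on $a\in\mathcal E^{s,w}$, then $a$ lifts to $\pi_{w-s}(R^w/R^{w+r+1})$.

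**(F2)** The filtered spectra $t\mapsto R^t/R^{t+k}$, for $k\ge1$, form a tower of $E_\infty$-$R$-algebras.

**(F3)** The graded $E_\infty$-$H$-algebra $\mathrm{gr}R$ is the totalization of the cosimplicial commutative algebra $A_*^{\otimes\bullet}$. Its power operations are therefore the algebraic Steenrod operations of [Ma]. Explicitly, for $a\in\mathcal E^{s,w}$, the induced map $H_*(D_2S^{w-s})\to\pi_*\mathrm{gr}^{2w}R$ sends the generator of degree $2w-s-i$ to $Sq^ia$. This class is zero for $i<0$.

Here $D_2Y=(Y\wedge Y)_{hC_2}$.

Let $Y=R^W/R^{W+r+1}$. A linear functional on $\pi_d\mathrm{gr}^WR$ defines an $H$-linear map $\mathrm{gr}^WR\to\Sigma^dH$, and hence a class in $H^d(Y)$. Call such classes *linear*.

**Lemma 4.1.** *Let $W,r,\sigma\ge1$ with $2^{\nu(W)}\ge4^\sigma r$. If $\xi\in H^{W-\sigma}(Y)$ is linear, then so is $Sq^r\xi$. Here $Sq^r$ is the topological Steenrod square.*

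*Proof.* Put $d=W-\sigma$. Restrict all filtered objects to weights $u\ge0$, and let $M$ be the $R$-module with $M^u=R^{W+u}$.

Since $R$ is connective in each weight, there is a unique $R$-module $K(u,n)$ whose only nonzero homotopy group is $\mathbb F_2$ in weight $u$ and degree $n$. The functor $\mathrm{gr}$ is left adjoint to the functor that gives a graded module zero transition maps. Therefore
$$[M,K(u,n)]_R=\operatorname{Hom}\big(\pi_n(H\otimes_{\mathrm{gr}R}\mathrm{gr}M)^u,\ \mathbb F_2\big).\tag{9}$$
For $u=0$ this is the dual of $\pi_n\mathrm{gr}^WR$. So the linear classes are exactly those obtained from maps $M\to K(0,n)$ by applying the functor $N\mapsto N^0/N^{r+1}$.

*Claim: the group (9) vanishes for $n=d+r$ and $1\le u\le r$.*

Use the spectral sequence
$$\operatorname{Tor}_p^{\mathcal E}(\mathbb F_2,\pi_*\mathrm{gr}M)\Longrightarrow\pi_*(H\otimes_{\mathrm{gr}R}\mathrm{gr}M),$$
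and compute Tor with the normalized bar complex. A term of bar degree $p$, weight $u$ and total Adams filtration $\sigma'$ contributes to homotopy degree $W+u-\sigma'+p$. If this degree is $d+r$, then $\sigma'\le\sigma+p$.

Every bar entry has Adams filtration at least one. So for these $u$ and $\sigma'$, the module entry has filtration at most $\sigma$ in bar degrees $p$ and $p+1$, and at most $\sigma+1$ in bar degree $p-1$.

By Theorem A(1), the map $\mathcal E\otimes\mathcal E^{*,W}\to\pi_*\mathrm{gr}M$ is, in weights at most $r$, bijective in filtrations at most $\sigma$ and injective in filtration $\sigma+1$. It therefore induces an isomorphism on the Tor group in question. Its source is free on generators of weight zero, so that Tor group vanishes. This proves the claim.

The cosimplicial object defining $\Gamma(\Sigma^uH)$ is split. Hence $N_u=\Sigma^{d+r-u}\Gamma(\Sigma^uH)$ equals $\Sigma^{d+r}H$ in weights $0,\dots,u$, and is zero in higher weights. The natural maps $\Sigma\Gamma\to\Gamma\Sigma$ give $R$-module maps
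$$K(0,d+r)=N_0\to N_1\to\dots\to N_r.$$
These are the identity in weight zero, and the cofiber of $N_{u-1}\to N_u$ is $K(u,d+r)$.

Represent $\xi$ by a map $M\to K(0,d)=\Sigma^d\Gamma H$, and compose it with
$$\Sigma^d\Gamma(Sq^r):\Sigma^d\Gamma H\to N_r.$$
The functor $N\mapsto N^0/N^{r+1}$ takes this composite to $Sq^r\xi$. By the claim, the composite lifts successively to $N_{r-1},\dots,N_0$. So $Sq^r\xi$ is linear. ∎

**Proof of Theorem C.** Let $r$ be the power of 2 with $i<r\le2i$. Put $m=w-s$ and $W=2w$. Suppose that $d_2,\dots,d_{r+1}$ vanish on $a$. By (F1) and (F2), the quadratic construction on a lift of $a$ gives a map
$$\phi:D_2S^m\longrightarrow Y=R^W/R^{W+r+1}.$$
We have $D_2S^m=\Sigma^m\mathbb{RP}_m^\infty$. For $n\ge m$, write $x^n$ for its cohomology generator in degree $m+n$.

Choose a functional on $\mathcal E^{s+i,W}$ that takes the value 1 on $Sq^ia$. Let $\xi\in H^{W-s-i}(Y)$ be the corresponding linear class. By (F3), $\phi^*\xi=x^{w-i}$.

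We have $2^{\nu(W)}\ge4^{s+i}\cdot2i\ge4^{s+i}r$, so $Sq^r\xi$ is linear by Lemma 4.1. By (F3), $\phi^*Sq^r\xi$ is computed by evaluating a functional on $Sq^{i-r}a$. This class is zero because $i<r$. Hence
$$0=\phi^*Sq^r\xi=Sq^rx^{w-i}=\binom{w-i}{r}x^{w-i+r}.$$
But $2r$ divides $w$ and $0<i<r$. So the binary expansion of $w-i$ contains $r$, and the binomial coefficient is odd. This is a contradiction. ∎

## 5. Nontrivial families on the 6-line

To treat $\mathsf d_n$ and $f_n$ we need one calculation below the stable range.

**Proposition 5.1.** *Every nonzero element of $\mathcal E^{6,36}$ or $\mathcal E^{6,44}$ generates a nontrivial family.*

We use the known groups $\mathcal E^{s}$ for $s\le3$, and the following low-degree facts [BR]:
$$\mathcal E^{5,8}=\mathcal E^{5,24}=0,\qquad\mathcal E^{5,16}=\mathbb F_2\{Ph_2\},\qquad h_0^4h_3=h_0^4h_4^2=0.$$
We also use the Burklund–Xu filtration of $S$, in which $\alpha_i$ has filtration $i$. Its spectral sequence (BXSS) has $E_1=S\otimes\mathcal E$, converges to $\bigoplus_kX_k$, and has $d_1\alpha_i=\alpha_{i-1}h_{i-1}$ [BX, LL]. Let $\iota_k$ generate $X_k^{0,k}$.

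*Proof.* Throughout, $v=9\cdot2^j$ or $v=11\cdot2^j$ with $j\ge0$. We show that $Sq^0$ is injective on $\mathcal E^{6,4v}$ if $v\ne36$. For $v=36$ we show that it is injective on the image of $Sq^0$. This suffices.

**Step 1: the groups $X_k^1$.** The module $F(k)\otimes F(1)$ is generated by one element in each degree $k+2^a$. By Lemma 2.2, for odd $k$ the module $Z(k,1)$ therefore has at most one generator in each degree $k+2^a$ with $2\le2^a\le k+1$, and no others.

By (6), $X_k^1$ is spanned by the products $h_a\iota_k$ and at most one further class in each of the following degrees.

| $k$ | 1 | 2 | 3 | 4 | 5 | 7 |
|---|---|---|---|---|---|---|
| degrees | none | 5 | 9, 13 | 9, 10 | 11, 13, 17 | 17, 19, 21, 27, 29 |

For $k=1$, (6) allows a further class in degree 5. There is none: since $Sq^3Sq^1=Sq^2Sq^2$, the only minimal relation of $F(1)$ in that degree is $Sq^4$.

**Step 2: reduction to $F(3)$.** The kernel of $Sq^0$ on $\mathcal E^{6,4v}$ comes from CESS differentials on $X_2^{3,4v+1}$ and $X_4^{1,4v+2}$. The second group is zero by Step 1.

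The first group has rows 1 and 3 in (6). Row 3 vanishes, because $Z(2,3)$ is a quotient of $F(3)\otimes F(2)$, which is generated in degrees below 16 by (4). So the kernel is $\kappa(X_3^{2,2v+1})$, where
$$\kappa:X_3^{s,2t+1}\to X_2^{s+1,4t+1}\xrightarrow{d_3}\mathcal E^{s+4,4t}$$
is the edge map from row 1 followed by the CESS differential. It satisfies $\kappa(h_az)=h_{a+1}\kappa(z)$ for $a\ge1$.

Put $Z=Z(3,1)$. The group $X_3^{2,2v+1}$ has row 0 equal to $X_1^{2,v}$ and row 1 equal to $\operatorname{Ext}^{1,v+1}(Z)$.

**Step 3: $\kappa$ kills row 0.** For even $v$, the only term of (6) for $X_1^{2,v}$ is $\operatorname{Ext}^{0,v/2+1}(Z(1,2))$. It vanishes by Lemma 2.2(c).

For $v=9$, the BXSS has the classes $\alpha_0h_2^2$ and $\alpha_2h_0h_2=d_1(\alpha_3h_0)$. For $v=11$, it has $\alpha_0h_1h_3$ and $\alpha_1h_0h_3$, and the second supports a nonzero $d_1$.

So the image of row 0 under $\kappa$ is spanned by $h_4^2\kappa(\iota_3)$ or by $h_3h_5\kappa(\iota_3)$. Both vanish, since $\kappa(\iota_3)\in\mathcal E^{4,4}=\mathbb F_2\{h_0^4\}$.

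**Step 4: row 1 vanishes unless $v\in\{22,36\}$.** We first check that $U^{1,t}(Z)=0$ for $t=v+1$. For $t\ge16$ this is Lemma 2.2(c). For $t=10,12$, Lemma 2.2(b) and (2) give
$$U^{1,t}(Z)=U^{2,t}(\Phi F(2))=U^{2,t-1}(\Sigma\Phi F(1)).$$
By (2) and (3), $U^{2,t-2}(\Phi F(1))=U^{2,t-3}(\Sigma\mathbb F_2)=0$. So the displayed group embeds in
$$U^{1,t-2}(\Sigma\Phi^2F(1))\subset\operatorname{Ext}^{1,t-2}(\Sigma\Phi^2F(1)).$$
In this range the module has cells in degrees 5 and 9, joined by $Sq^4$. The only candidate is $h_0$ on the 9-cell. It does not survive, because $h_0h_2\ne0$.

By (7) and Step 1, $\operatorname{Ext}^{1,v+1}(Z)$ now embeds in $X_5^{1,v+1}\oplus X_7^{1,v+1}$. The table leaves only $v=18,22,36$. In the last two cases the group is spanned by $h_4z_7$ and $h_5z_5$ respectively, where $z_t$ spans $\operatorname{Ext}^{0,t}(Z)$.

For $v=18$ we have $X_4^{1,19}=0$, so $\operatorname{Ext}^{1,19}(Z)$ embeds in $\operatorname{Ext}^{2,19}(\Phi F(2))$. By (5), this is a subquotient of $\operatorname{Ext}^{1,10}(F(2)\otimes F(1))$. Filter the factor $F(1)$ by cells. By Step 1 the only candidate is $h_2\iota_2\otimes\alpha_2$, which equals $d_1(\iota_2\otimes\alpha_3)$. So the group vanishes.

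**Step 5: $v=22$.** Consider the CESS differential $d_2z_7\in X_1^{2,6}$. If it is zero, then $z_7$ lifts to $X_3^{1,13}$. In that case $\kappa(X_3^{2,45})\subset h_6\mathcal E^{5,24}=0$.

If it is nonzero, it is detected in the BXSS by $\alpha_2h_0^2$, because the other candidates $\alpha_0h_0h_2$ and $\alpha_1h_1^2$ are boundaries. The class $\alpha_2h_0^2h_4$ cannot be hit, since $\mathcal E^{2,14}=\mathcal E^{2,6}=0$. So $d_2(h_4z_7)\ne0$, and row 1 contributes nothing.

**Step 6: $v=36$.** The only BXSS candidate for $X_1^{2,4}$ is $\alpha_1h_0^2$, which supports a nonzero $d_1$. So $d_2z_5=0$, and $z_5$ lifts to $X_3^{1,9}$. The kernel of $Sq^0$ on $\mathcal E^{6,144}$ therefore lies in $h_7\mathcal E^{5,16}$. It remains to show that $h_7Ph_2$ is not in the image of $Sq^0$.

We have $X_2^{3,9}=0$. Indeed, its BXSS candidates are $\alpha_0\alpha_1h_1^3=d_1(\alpha_0\alpha_2h_1^2)$ and $\alpha_1\alpha_2h_0^3$, and the second supports a nonzero $d_1$. Also $\mathcal E^{5,8}=0$. So $Ph_2$ is detected in row 4 of the CESS for $\mathbb F_2$, by a class $z\in X_4^{1,10}$.

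By (6), the edge maps
$$X_3^{s-1,t}\to X_2^{s,2t-1}\to X_4^{s,4t-2}$$
are bijective for $s=1$ and injective for $s=2$. So $z$ is the image of $\iota_3$, and $h_6z$ is the image of $h_4\iota_3$. The class $h_4\iota_3$ is nonzero, because $Sq^{16}$ is indecomposable and kills the generator of $F(3)$.

Hence $h_6z\ne0$ in $E_2^{2,4}$. It could only be hit from row 5, which vanishes in even internal degree. So $h_7Ph_2$ is detected in row 4, and it is not in the image of the edge map $Sq^0$. ∎

## 6. Proof of Theorem D

We use two cases of Bruner's formula ([BMMS, Ch. VI], restated in [LL]). For $a\in\mathcal E^{s,t}$ with $s\ge1$,
$$d_2(Sq^0a)=h_0Sq^1a\quad\text{if }t\text{ is even},\qquad d_3(Sq^1a)=Sq^2d_2(a)\quad\text{if }\nu(t)\ge s.\tag{10}$$

**(1)** The formula for $d_2(a_n)$ is (10). For $n\ge2s+2$, the class $Sq^1a_{n-1}\in\mathcal E^{s+1}$ has internal degree divisible by $4^{s+1}$. Its product with $h_0$ is nonzero by Theorem A(1).

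For the second assertion, let $\{b_n\}$ be any nontrivial family in $\mathcal E^{s-1}$. The Cartan formula gives
$$Sq^1(b_nh_{n+k})=Sq^1(b_n)\,h_{n+k+1}+b_{n+1}h_{n+k}^2.$$
For every sufficiently large $k$, Theorem A(1) shows that this is nonzero for all $n$. Starting from $\{h_n\}$, induction on $s$ gives infinitely many such families on each line $s\ge2$.

**(2)** We have $Sq^1p_j=h_jp'_j$, $Sq^1D_3(j)=K_j$ and $Sq^1p'_j=T_j$; see [BX, §1]. These classes on the 5-line are nonzero by [Li, C]. Apply part (1) with $s=4$.

**(3)** With the convention $f_0=Sq^1c_0$, the classes $Sq^2\mathsf d_0\in\mathcal E^{6,36}$ and $Sq^2f_0\in\mathcal E^{6,44}$ are nonzero; they are the classes usually called $r$ and $y$ [BNT]. By Proposition 5.1, $Sq^2\mathsf d_n\ne0$ and $Sq^2f_n\ne0$ for all $n$.

The internal degree of $\mathsf d_n$ is $9\cdot2^{n+1}$. For $n\ge12$ it is divisible by $2\cdot4^6$, so Theorem C applies with $i=2$.

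For $f_n=Sq^1c_n$, we use (10), the Cartan formula and $Sq^1Sq^1=0$ to obtain Bruner's formula
$$d_3(f_n)=Sq^2(h_0f_{n-1})=h_1Sq^2f_{n-1}\in E_3^{7,W+2},\qquad W=11\cdot2^{n+1}.$$
Let $n\ge12$. Theorem A(1) gives $\mathcal E^{5,W+1}=h_0\mathcal E^{4,W}$ and $\mathcal E^{6,W+1}=h_0\mathcal E^{5,W}$. So every $d_2$-boundary in $\mathcal E^{7,W+2}$ lies in $h_0^2\mathcal E^{5,W}$.

Theorem A(1) with $u=2$ also shows that
$$\big(h_1\otimes\mathcal E^{6,W}\big)\oplus\big(h_0^2\otimes\mathcal E^{5,W}\big)\longrightarrow\mathcal E^{7,W+2}$$
is injective. Since $Sq^2f_{n-1}\ne0$, the class $h_1Sq^2f_{n-1}$ is not a $d_2$-boundary. ∎
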